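\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain} \numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\K{\mathcal{K}}
\def\Lb{\mathcal{L}}
\def\tS{\tilde{S}}
\def\dra{\dashrightarrow}
\def\ra{\rightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
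\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Birational superrigidity is not open in families of smooth Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Pukhlikov's Conjecture in families}

Call a smooth complex Fano variety \emph{prime} if the canonical
class generates its Picard group. Our starting point is:

\begin{conj}\cite[\S5]{P}\label{puk}
Prime Fano varieties of dimension at least $4$ are birationally
rigid, and those of dimension at least $5$ are birationally
superrigid.
\end{conj}

This holds for hypersurfaces \cite{dF}, and for complete
intersections whose dimension is at least ten times their
codimension \cite{Z1}. Castravet \cite{Ca} disproved it by fibering
theta divisors on moduli spaces of bundles into uniruled varieties.
One may try to save the conjecture by adding a hypothesis, such as a
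bound on the degree, a condition on the Betti numbers, or a
regularity condition on the equations. Hypotheses of this kind are
open in families. They can characterize superrigidity only if the
following question has a positive answer.

\begin{question}\label{open}
Is birational superrigidity an open condition in smooth families of
prime Fano varieties?
\end{question}

Corti conjectured openness for birational rigidity
\cite[Conjecture~1.4]{Co}. Counterexamples were given by Cheltsov
and Grinenko \cite{CG} for rigidity, and by Cheltsov and Park
\cite[Example~6.3]{CP} and Zhuang \cite{Z2} for superrigidity. In
all of them, openness fails at a singular variety. We know of no
earlier smooth example. Here we answer Question \ref{open}
negatively in every large dimension.

\begin{thm}\label{main}
For every sufficiently large $n$ there is a smooth projective family
$\{X_t\}$ of prime Fano $n$-folds, over a Zariski neighborhood of
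$0\in\AA^1$, such that:
\begin{enumerate}
\item $X_0$ is birationally superrigid;
\item for every $t\neq0$, the group $\Aut(X_t)$ is finite and
$\Bir(X_t)$ contains uncountably many involutions. In particular,
$X_t$ is not birationally superrigid.
\end{enumerate}
\end{thm}

It follows that the second half of Conjecture \ref{puk} fails even
when there are no fibrations of the kind used in \cite{Ca}.

\begin{cor}\label{solid}
In every sufficiently large dimension there is a prime Fano variety
which is not birationally superrigid, but has no dominant rational
map with uniruled general fiber to a variety of positive dimension.
\end{cor}

We use the following terminology.

\begin{defn}
A prime Fano variety $X$ is \emph{birationally superrigid} if every
birational map from $X$ to a Mori fiber space is an isomorphism. A
\emph{movable boundary} on $X$ is $M=\frac1d\mathcal{M}$, where
$\mathcal{M}\subset|-dK_X|$ is a linear system without fixed
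components.
\end{defn}

By the Noether--Fano inequality \cite{Co}, $X$ is superrigid if
$(X,M)$ is canonical for every movable boundary $M$. In this case
$\Bir(X)=\Aut(X)$, and $X$ has no rational fibration into uniruled
varieties over a base of positive dimension \cite[Prop.~5.1]{P},
\cite[Prop.~1.3]{Ca}. We write lc for log canonical, and $A(v)$ for
the log discrepancy of a divisorial valuation $v$. When a divisor is
needed, $M$ is represented by an average of many general members.

\section{Counterexamples using Grassmannians of lines}

Throughout, $n$ is sufficiently large. Let $V=\CC^{n+2}$ and
$G=\Gr(2,V)$. Let $U$ be the tautological subbundle and $H=\det
U^*$. We keep these names for all pull-backs, and also write $U$ for
a point of $G$. Choose $\omega_1,\dots,\omega_n\in\Lambda^2V^*$ and
$Q\in H^0(G,2H)$ whose coefficients are algebraically independent
over $\QQ$. Put
$$Y=\{\omega_1=\dots=\omega_n=0\}\subset G,\qquad
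\pi:X=\{y^2=Q\}\ra Y,$$
where $y$ is the fiber coordinate on $H$. Both varieties are smooth
of dimension $n$, with $K_Y=-2H$ and $K_X=-H$, and $H$ is very ample
on $X$. Let $\tau$ be the covering involution. The ramification
divisor $R=\{y=0\}$ is ample on $X$ and is a complete intersection
in $G$. By Lefschetz's theorem, $H^i(X,\ZZ)=H^i(G,\ZZ)$ for
$i\leq6$. In particular, $X$ is a prime Fano variety.

\begin{thm}\label{rigid}
The variety $X$ is birationally superrigid.
\end{thm}

All choices of $(\omega_i,Q)$ are conjugate under $\Aut(\CC)$, and
they form a set of full measure. In proving Theorem \ref{rigid} we
may therefore impose any condition which holds on a set of positive
measure. The main work is the following statement, proved in Section
\ref{two}.

\begin{prop}\label{key}
Let $M$ be a movable boundary on $X$.
\begin{enumerate}
\item $\mult_ZM\leq1$ for every subvariety $Z$ of codimension $2$.
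\item The non-lc locus of $(X,\frac32M)$ has dimension less than
$n/100$.
\end{enumerate}
\end{prop}

The idea is that a large lc center has a normal bundle with small
determinant (Section \ref{adj}). A vanishing theorem shows that this
almost never happens (Section \ref{normal}). The vanishing theorem
rests on a curvature estimate which holds when the $\omega_i$ are
chosen at random (Section \ref{linear}). Small centers are excluded
by the method of Zhuang \cite{Z1}, as follows.

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that $v(M)>A(v)-1$ for an exceptional divisorial valuation
$v$. By Proposition \ref{key}(1), the center of $v$ has codimension
at least $3$. Hence $A(v)\geq3$ and $\frac32v(M)>A(v)$, so the
center lies in the non-lc locus of $(X,\frac32M)$.

Let $k=\lceil n/100\rceil$. Cut $X$ by $k$ general hyperplanes
through a general point $x$ of the center, obtaining $(X',M')$. By
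Proposition \ref{key}(2) and inversion of adjunction, $(X',M')$ is
not lc at $x$, while $(X',\frac32M')$ is lc outside a finite set.
So the multiplier ideal $J$ of $\frac43M'$ has finite colength.
Since $K_{X'}=(k-1)H$, Nadel vanishing gives
\begin{equation}\label{nadel}
\dim\O_{X'}/J\leq h^0(X',(k+1)H)\leq2h^0(G,(k+1)H)
\leq2\binom{n+k+2}{k+1}^2<2^{n/5}.
\end{equation}

Some valuation $v'$ centered at $x$ has $v'(M')>A(v')$, and so
$v'(J)>\frac13A(v')$. Thus $J$ has lc threshold less than $3$ at
$x$. The same holds for a monomial degeneration of $J$. By Howald's
formula \cite{Ho}, there are weights $w_1,\dots,w_{n-k}\geq0$ such
that every monomial in this ideal has weight greater than
$\frac13\sum w_i$. No squarefree monomial in the
$\lfloor(n-k)/3\rfloor$ lightest variables has such a weight. Hence
$\dim\O_{X'}/J\geq2^{\lfloor(n-k)/3\rfloor}$, contrary to
(\ref{nadel}).
\end{proof}

Let $\PP_X(U)$ be the bundle of lines $l\subset U$. Let $h=c_1(l^*)$
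be the pull-back of the hyperplane class of $\PP(V)$. For
$0\neq\lambda\in V^*$, let $Z_\lambda\subset X$ be the zero scheme
of the section $\lambda$ of $U^*$. When $Z_\lambda$ has codimension
$2$, its blow-up is $\tilde X=\{\lambda(l)=0\}\subset\PP_X(U)$, with
exceptional divisor $E=\PP_{Z_\lambda}(U)\sim H-h$.

The Schubert class $\sigma_{a,b}$ on $G$ has degree equal to the
number of standard tableaux of shape $(n-b,n-a)$. Also $h^{j+1}$
pushes forward to $\sigma_j$. On $\tilde X$ this gives
\begin{equation}\label{numbers}
h^n=2,\qquad Hh^{n-1}=2n,\qquad H^2h^{n-2}=(n+2)(n-1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let
$$X_t=\{\omega_1=\dots=\omega_{n-1}=0,\quad\omega_n=ty,\quad y^2=Q\},$$
so that $X_0=X$. Since $X$ is not ruled, the linear algebraic group
$\Aut(X)$ is finite. For $t$ in a Zariski neighborhood of $0$, the
variety $X_t$ is therefore a prime Fano variety with
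$H^0(T_{X_t})=0$, and $\Aut(X_t)$ is finite.

For $t\neq0$, the variety $X_t$ is embedded in $G$. The numbers
(\ref{numbers}) are the same for $X_t$. So for general $\lambda$,
the map
$$X_t\dra\PP(\ker\lambda),\qquad U\mapsto U\cap\ker\lambda,$$
has degree $2$ and defines a birational involution $\iota_\lambda$.
For general $U$ we have $U\cap\iota_\lambda(U)=U\cap\ker\lambda$.
Hence those $\lambda$ which give the same involution lie in a proper
subspace of $V^*$. So there are uncountably many distinct
$\iota_\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{solid}]
Take the geometric generic fiber of this family, viewed as a complex
variety through an isomorphism $\overline{\CC(t)}\cong\CC$. By the
argument just given, it is not superrigid. Suppose that it has a
fibration as in the statement. Then it has a pencil whose members
are covered by rational curves. After a finite base change, this
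pencil specializes to a pencil on $X$. Being covered by rational
curves passes to limits \cite[IV.1]{K}. So the moving part of the
limit pencil fibers $X$ into uniruled varieties. This contradicts
Theorem \ref{rigid}.
\end{proof}

\begin{rmk}
For $n=3$ the $X_t$ are Gushel--Mukai threefolds, which are not
rigid. Our proof gives no explicit bound for $n$. We also do not
decide whether the variety in Corollary \ref{solid} is birationally
rigid. If it is not, then Corti's conjecture also fails for smooth
Fano varieties.
\end{rmk}

\section{Description of the linear section $Y$}\label{linear}

\begin{lemma}\label{general}
\begin{enumerate}
\item Every $(n-2)$-dimensional family of lines on $Y$ sweeps out a
subset of dimension $n-1$.
\item There is no $U\in Y$ and $0\neq\lambda\in(V/U)^*$ such that
the plane $U\otimes\lambda\subset\Omega_{G,U}$ is conormal to $Y$.
\item For every $\lambda\neq0$, the scheme $Z_\lambda$ is smooth of
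codimension $2$ outside a set of dimension at most $(n+7)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three statements are parameter counts.

(1) For $l\subset U$, the forms $\omega_i(l,-)$ on $V/U$ make an
$n\times n$ matrix $C_l$. Lines on $Y$ through $U$ correspond to
pairs $l\in\PP(U)$, $w\in\PP(\ker C_l)$. In particular, lines cover
$Y$. The matrices $C_l$ for two distinct $l\subset U$ can be
prescribed independently. So $C_l$ has corank $j$ in codimension at
least $j^2$ in $\PP_Y(U)$, and $\det C_l$ vanishes on all of
$\PP(U)$ in codimension at least $3$ in $Y$. The pointed lines for
which $j\geq2$, or for which the determinant vanishes identically,
thus form a set of dimension at most $n-2$. Outside this set, the
map from pointed lines to $Y$ has finite fibers.

(2) The conormal space is a general $n$-dimensional subspace of
$\Omega_{G,U}$. Containing a given plane is a condition of
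codimension $2n$, and $\lambda$ has $n-1$ parameters. This leaves
codimension $n+1>\dim Y$.

(3) Let $G_\lambda=\Gr(2,\ker\lambda)$. Consider triples
$(\lambda,U_1,U_2)$ with $U_i\in G_\lambda$ and $U_1\cap U_2=0$.
They have $5n-3$ parameters. Suppose that the $\omega_i$ vanish
non-transversally on $G_\lambda$ at both points. Vanishing imposes
$2n$ conditions. Pairing $U_1$ and $U_2$ with a complement of
$U_1+U_2$ in $\ker\lambda$ gives two independent $n\times(2n-6)$
matrices. Both must drop rank, which imposes $2(n-5)$ more
conditions. So for general $\omega_i$, these triples form a set of
dimension at most $n+7$.

The other singular points of $Z_\lambda$ lie over singular zeros of
$Q$ on the transversal part of $Y\cap G_\lambda$. There is a
Pl\"ucker coordinate which is nonzero at $U_1$ and vanishes doubly
at $U_2$, and conversely. So quadrics have independent $1$-jets at
the two points. For general $Q$, the corresponding triples form a
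set of dimension at most $n-1$.

This bounds the dimension of every component of the singular locus
that contains two points with $U_1\cap U_2=0$. In any other
component, all points meet a fixed $U_1$. The set $\{U\in Y:l\subset
U\}$ is a projective space whose dimension is the corank of $C_l$,
hence at most $\sqrt{n+1}$. So such a component has dimension at
most $1+\sqrt{n+1}$.
\end{proof}

Give $V$ its standard Hermitian metric. An orthonormal basis
$u=(u_1,u_2)$ of $U$ identifies $T_UG$ with the pairs
$(\xi_1,\xi_2)\in(U^\perp)^2$. Then $T_UY$ is the kernel of the
$n\times2n$ matrix
$$\Theta_u(\xi_1,\xi_2)=\bigl(\omega_i(\xi_1,u_2)+\omega_i(u_1,\xi_2)\bigr)_i.$$
Let $s_1(u)\leq\dots\leq s_n(u)$ be the eigenvalues of $|\xi_1|^2$
relative to $|\xi_1|^2+|\xi_2|^2$ on $\ker\Theta_u$. Let $\nu$ be
the arcsine law on $[0,1]$, the probability measure with density
proportional to $(s(1-s))^{-1/2}$.

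\begin{lemma}\label{balanced}
Let $\delta=10^{-3}$. For a set of $(\omega_i)$ of positive measure,
\begin{equation}\label{arcsine}
\Bigl|\tfrac1n\#\{i:s_i(u)\leq s\}-\nu([0,s])\Bigr|\leq\delta
\qquad(0\leq s\leq1)
\end{equation}
holds for every orthonormal basis $u$ of every $U\in Y$.
\end{lemma}

\begin{proof}
Take the $\omega_i$ to be independent standard complex Gaussians.
For a fixed orthonormal pair $u$ in $V$, the matrix $\Theta_u$ is
standard Gaussian. Its kernel is a uniformly distributed $n$-plane
in $\CC^{2n}$. By \cite[Lemma~1.1, Prop.~2.1]{HP}, the empirical
measure of the $s_i(u)$ satisfies a large deviation principle at
speed $n^2$, whose rate function vanishes only at $\nu$. So
(\ref{arcsine}), with $\delta/2$ in place of $\delta$, fails with
probability at most $e^{-cn^2}$ for some $c>0$.

Let $r=\lceil\sqrt n\rceil$. Suppose that $r$ of the $n$ singular
values of $\Theta_u$ are at most $n^{-3}$. Consider the
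corresponding $r$-dimensional space of combinations of rows, and
choose its largest Pl\"ucker coordinate. By Cramer's rule, there are
then $r$ rows each within $n^{-2}$ of the span of the remaining
$n-r$ rows. This has probability at most $2^nn^{-4nr}$.

The set of orthonormal pairs has an $n^{-10}$-net with $e^{O(n\log
n)}$ points. So with probability tending to $1$, neither bad event
occurs at any point of the net, and $\sum|\omega_i|^2\leq n^4$.

Now let $u$ be a basis of $U\in Y$, and let $u'$ be a nearest point
of the net. A unit vector $\xi\in\ker\Theta_u$ is within
$O(n^{-10})$ of its projection $\xi'$ to the domain of
$\Theta_{u'}$, and $\Theta_{u'}\xi'=O(n^{-8})$. Require $\xi'$ to be
orthogonal to the singular vectors whose singular values lie in
$(0,n^{-3}]$. This imposes fewer than $r$ linear conditions, and
puts $\xi'$ within $O(n^{-5})$ of $\ker\Theta_{u'}$. The min-max
principle gives
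$$s_{i-r}(u')-o(1)\leq s_i(u)\leq s_{i+r}(u')+o(1)\qquad(r<i\leq n-r),$$
and (\ref{arcsine}) follows.
\end{proof}

From now on we assume (\ref{arcsine}).

\section{Normal bundles of large subvarieties}\label{normal}

Let $S\subset X$ be an irreducible subvariety of dimension $k$ and
codimension $m$. On a sufficiently high resolution $f:\tS\ra S$, the
saturation $T$ of $T_{\tS}$ in $f^*T_X$ is a subbundle. Put
$N_S=f^*T_X/T$. This bundle is compatible with further blow-ups,
which we make freely.

\begin{prop}\label{det}
Assume that $k\geq n/100$ and $m\geq2$.
\begin{enumerate}
\item The class $H-\det N_S$ is not big.
\item Suppose that $\frac32H-\det N_S$ is big. Then $m=2$. Moreover,
there are a line bundle $\Lb$ on $\tS$ with $H-2\Lb$ big, and a
nonzero $\varphi\in\Sym^2V^*\otimes H^0(\Lb)$, such that
$U\subset\ker\varphi$ at every point of $\tS$.
\end{enumerate}
\end{prop}

Say that a line bundle on a smooth projective variety over $Y$ is
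\emph{below} $t$ if it is numerically equivalent to $tH-A-F$. Here
$A$ is an ample $\QQ$-divisor, and $F$ is a simple normal crossing
$\QQ$-divisor with coefficients in $[0,1)$. If $tH-\Lb$ is big, then
after blowing up, $\Lb$ plus a suitable effective divisor is below
$t$.

\begin{lemma}\label{vanishing}
There is an absolute constant $0<\theta\leq1/100$ with the following
property. Let $\tS$ be a smooth projective variety over $Y$, of
dimension $k\geq n/100$. Let $\Lb$ be below $t$, and let $a\geq0$.
Then $H^q(\tS,\Sym^aU\otimes\Lb)=0$ in each of these cases:
\begin{enumerate}
\item $t\leq\theta a$ and $q\leq k/2$;
\item $t\leq\frac34a$ and $k-q\geq(1-\theta)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth finite cover on which $F$ becomes integral. Then
$\Lb$ is a direct summand of the push-forward of $\Lb+F$. So we may
assume $F=0$.

On $\PP_Y(U)$, the classes $H$ and $h$ have curvature forms
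$$\gamma_H=|\xi_1|^2+|\xi_2|^2,\qquad\gamma_h=|\xi_0|^2+|\xi_1|^2,$$
where $u_1$ spans $l$ and $\xi_0$ is the fiber direction. Put
$(\beta,z)=(\theta,1)$ in case (1), and $(\beta,z)=(\frac34,15)$ in
case (2). Let
$$\Psi=(1-\beta)\gamma_H-\gamma_h,\qquad\Gamma=\gamma_H+z\gamma_h.$$
The eigenvalues of $\Psi$ relative to the K\"ahler form $\Gamma$ are
$-1/z$ and the numbers $(1-\beta-s_i)/(1+zs_i)$. They all lie in
$[-1,1]$.

We claim that $\Psi$ has nonnegative trace on every tangent subspace
of dimension $j=k+1-q$. In case (1), choose $\eta$ with
$\nu([1-\eta,1])=\delta$, and take $\theta\leq\eta/8$. By
(\ref{arcsine}), at most $n/500$ of the $s_i$ exceed $1-\eta$, while
$j\geq n/200$. So the trace is at least $j\eta/4-j\theta-1>0$. In
case (2), we use $\int d\nu/(1+zs)=(1+z)^{-1/2}$, which gives
$$\int\frac{1/4-s}{1+15s}\,d\nu=\frac1{16}-\frac1{20}=\frac1{80}.$$
So the trace is at least $n/80-\delta n-1-\theta n>0$.

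The group in question is $H^q(\PP_{\tS}(U),\Lambda^{-1})$, where
$\Lambda\equiv(a-t)H-ah+A$. The curvature of $\Lambda$ is at least
$a\Psi+\gamma_A$, where $\gamma_A$ is a K\"ahler form of class $A$
on $\tS$. Use the K\"ahler form $\Gamma+\epsilon\gamma_A$ on
$\PP_{\tS}(U)$, with $1/\epsilon>a(k+1)$. On a $j$-dimensional
tangent subspace, let $g_1,\dots,g_j\in[0,1]$ be the eigenvalues of
$\Gamma$. The trace of $\gamma_A$ is $\sum(1-g_i)/\epsilon$, and it
is positive because $j\geq2$.

If some $g_i=0$, the trace of the curvature is at least
$1/\epsilon-a(k+1)>0$. Otherwise the subspace injects into a tangent
space of $\PP_Y(U)$. The claim then bounds the trace from below by
$(1/\epsilon-a)\sum(1-g_i)>0$. So the $j$ smallest curvature
eigenvalues have positive sum at every point. The
Bochner--Kodaira--Nakano inequality \cite[Chapter~VII]{De} gives
$H^j(K+\Lambda)=0$. The lemma follows by Serre duality.
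\end{proof}

A bundle \emph{of weight at least} $p$ is a direct sum of bundles
$\Sym^aU\otimes H^{-b}$ with $a,b\geq0$ and $a+2b\geq p$. By Lemma
\ref{vanishing}, its twist by a line bundle below $t$ has $H^q=0$ if
\begin{align}
&t\leq\theta p\quad\text{and}\quad q\leq k/2,\qquad\text{or}\label{v1}\\
&(t,p)\in\{(1,2),(\tfrac32,3)\}\quad\text{and}\quad
k-q\geq(1-\theta)n.\label{v2}
\end{align}
Let $\K$ be the kernel of the evaluation map
$\Lambda^2V^*\otimes\O\ra H$.

\begin{claim}\label{complex}
Let $\Omega$ be $\Omega_X$ or $\Omega_Y$. The bundle
$\Lambda^b\Omega\otimes\Sym^{a_1}\K^*\otimes\dots\otimes\Sym^{a_r}\K^*$
is quasi-isomorphic to a bounded complex in degrees $\geq-(b+r)$.
For $q\geq0$, the term in degree $-q$ has weight at least $b+q$.
\end{claim}

\begin{proof}
The bundle $\Omega_X$ is the cohomology of the monad
$$\mathcal{A}=(H^{-1})^{\oplus n}\oplus H^{-2}\ \ra\
\mathcal{B}=(U\otimes V^*)\oplus H^{-1}\ \ra\ \End U,$$
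whose first map is given by the differentials of the equations. For
$\Omega_Y$, omit the last summand of $\mathcal{A}$ and of
$\mathcal{B}$. So $\Lambda^b\Omega$ is represented by a complex with
terms
$\Sym^i\mathcal{A}\otimes\Lambda^{b-i-e}\mathcal{B}\otimes\Sym^e\End U$
in degree $e-i$. Each $\Sym^a\K^*$ is the cokernel of an injection
from a sum of copies of $H^{-1}$ to a trivial bundle. Together these
resolutions contribute copies of $H^{-i'}$ in degree $-i'$, for
$0\leq i'\leq r$.

Consider a term with $q=i+i'-e\geq0$. Since $\End U\otimes
H^{-1}=U\otimes U$, it is a sum of bundles $\Sym^aU\otimes H^{-b'}$
with $b'\geq0$. Its weight is at least $2i+2i'+(b-i-e)\geq b+q$.
\end{proof}

The next statement is a form of the argument of Clemens, Ein
\cite{E} and Voisin \cite{V} on subvarieties of generic complete
intersections. Let $T'$ be the saturation of $T_{\tS}$ in $T_Y$, and
let $N'=T_Y/T'$. We may assume that $N'$ is a vector bundle on $\tS$.

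\begin{claim}\label{generate}
The images of the homomorphisms $\K\ra N'$ span $N'$.
\end{claim}

\begin{proof}
Put $\hat N=T_G/T'$, so that $0\ra N'\ra\hat N\ra H^{\oplus n}\ra0$
is exact. The coefficients of the $\omega_i$ are algebraically
independent. So any element of $(\Lambda^2V^*)^{\oplus n}$ equals
$(\partial\omega_i)$ for some derivation $\partial$ of $\CC$. Base
change along $1+\epsilon\partial:\CC\ra\CC[\epsilon]$ deforms
$\tS\ra G$ to first order, inside
$\{\omega_i+\epsilon\partial\omega_i=0\}$. This gives a section of
$\hat N$ which lifts $-(\partial\omega_i)$.

Hence the evaluation map lifts to $(\Lambda^2V^*)^{\oplus
n}\otimes\O\ra\hat N$, and this lift restricts to $\K^{\oplus n}\ra
N'$. The bundle $\hat N$ is generated by $\mathfrak{gl}(V)$, whose
elements map to $n$-tuples of linear forms in $H^{\oplus n}$.
Subtracting the lifts of these forms gives global sections of $N'$.
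These sections and the image of $\K^{\oplus n}$ generate $N'$.
Finally, $\O$ is itself spanned by maps from $\K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{det}]
Let $b=\lceil403/\theta\rceil$. Suppose that $\frac32H-\det N_S$ is
big.

\emph{Case $m>b$.} The map $T\ra T'$ is generically an isomorphism.
So $\det N_S+H-\det N'$ is effective, and $\frac52H-\det N'$ is big.

Work at the generic point of $\tS$. Choose global maps
$\psi_1,\dots,\psi_{400}:\K\ra N'$ in turn, each of maximal rank
modulo the images of its predecessors. These ranks are
nonincreasing and their sum is at most $m$. So the last one, $r$, is
at most $n/400\leq k/4$. Let $I$ be the sum of all $400$ images. Let
$\K_0$ be the kernel of $\psi_{400}$ modulo the previous images; it
has codimension $r$. Every global map $\psi$ sends $\K_0$ into $I$,
since otherwise $\psi_{400}+c\psi$ has larger rank for general
$c\in\CC$. (This observation is due to Flanders.)

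Let $v_1,\dots,v_r$ span a complement of $\K_0$. By Claim
\ref{generate}, $N'$ has a basis made of vectors in the images of
the $\psi_i$ and vectors of the form $\psi(v_j)$. Omit $b$ of them.
The exterior product of the others is a value of a homomorphism
$$\bigotimes_{i=1}^{400}\Lambda^{e_i}\K\ \otimes\
\bigotimes_{j=1}^r\Sym^{a_j}\K\ \ra\ \Lambda^{m-b}N'.$$
Here the factor $\Lambda^{e_i}\K$ maps by $\Lambda^{e_i}\psi_i$. The
factor $\Sym^{a_j}\K$ maps by the polarization of
$v\mapsto\bigwedge_\psi\psi(v)$, where $\psi$ runs over the $a_j$
maps used with $v_j$. In particular, this homomorphism is nonzero.
Each $\Lambda^e\K\otimes H$ is globally generated, so
$$H^0\Bigl(\tS,\ H^{400}\otimes\det N'\otimes\Lambda^b\Omega_Y\otimes
\bigotimes_{j=1}^r\Sym^{a_j}\K^*\Bigr)\neq0.$$
After adding an effective divisor, $H^{400}\otimes\det N'$ is below
$403\leq\theta b$. Since $b+r\leq k/2$, Claim \ref{complex} and
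(\ref{v1}) show that this group is zero, a contradiction.

\emph{Case $m\leq b$.} Add an effective divisor to $\det N_S$ to get
$\Lb_0$ below $\frac32$. The inclusion $N_S^*\subset\Omega_X$ gives
a nonzero $\alpha\in H^0(\Lambda^m\Omega_X\otimes\Lb_0)$. If
$m\geq3$, this contradicts Claim \ref{complex} and (\ref{v2}). If
$m=2$ and $H-\det N_S$ is big, we can take $\Lb_0$ below $1$ and
reach the same contradiction. This proves (1) and the first
assertion of (2).

Now let $m=2$. By (\ref{v2}), the terms of negative degree in Claim
\ref{complex} contribute nothing to $H^0$. So there is a section
$\hat\alpha$ of $\Lambda^2\mathcal{B}\otimes\Lb_0$ whose image in
$\Lambda^2(\mathcal{B}/\mathcal{A})\otimes\Lb_0$ is $\alpha$. We have
$$\Lambda^2\mathcal{B}=(\Sym^2U\otimes\Lambda^2V^*)\oplus
(U\otimes H^{-1}\otimes V^*)\oplus(H^{-1}\otimes\Sym^2V^*).$$
By Lemma \ref{vanishing}(2), the first two summands have no sections
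after twisting by $\Lb_0$. So $\hat\alpha$ is a nonzero
$\varphi\in\Sym^2V^*\otimes H^0(\Lb)$, where $\Lb=\Lb_0-H$. The class
$H-2\Lb$ is big.

As a $2$-form on $\Hom(U,V)$,
$$\hat\alpha(\xi',\xi)=\varphi(\xi'u_1,\xi u_2)-\varphi(\xi'u_2,\xi u_1).$$
It descends to $T_X$. So it vanishes when $\xi'\in\End U$ and $\xi$
comes from a tangent vector of $X$. Since $\xi'u_1$ and $\xi'u_2$
are arbitrary in $U$, we get $\varphi(U,\xi(U))=0$.

Suppose first that $S\not\subset R$. At a general point of $S$, this
equation holds for all $\xi$ tangent to $Y$. For $u\in U$, the form
$\lambda=\varphi(u,-)$ then vanishes on $U$, and $U\otimes\lambda$
is conormal to $Y$. By Lemma \ref{general}(2), $\lambda=0$, as
required.

It remains to rule out $S\subset R$. There $dy$ is conormal to $S$,
so $\alpha$ has nonzero contraction with the kernel $\partial_y$ of
$d\pi$. But $\hat\alpha$ does not involve $dy$.
\end{proof}

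\section{Subadjunction on the double cover}\label{adj}

Let $M$ be a movable boundary, and let $c$ be its lc threshold at
the generic point of a subvariety $S$ of its base locus. Assume that
$S$ is the only lc center of $(X,cM)$ through that point.

\begin{prop}\label{sub}
\begin{enumerate}
\item The class $cH-\det N_S$ is pseudoeffective.
\item If $S$ has codimension $2$ and $\tau S\neq S$, then
$(c+1-c\mult_{\tau S}M)H-\det N_S$ is pseudoeffective.
\end{enumerate}
\end{prop}

Part (2) plays the role of the residual curves in Pukhlikov's
treatment of double spaces. We use Kawamata's subadjunction
\cite{Km} in the form given in \cite[\S\S3--4]{Am} and \cite{FH}.
Let $\Delta$ be a $\QQ$-divisor on a smooth variety. Suppose that at
the generic point of $S$ it is effective and lc, with a unique lc
place, centered at $S$. Each prime divisor $P$ on a model $\tS$ of
$S$ has a discriminant coefficient $b_P(\Delta)$, with the following
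properties.
\begin{itemize}
\item[(a)] In the projective case, $(K+\Delta)|_{\tS}-K_{\tS}-\sum
b_PP$ is nef on a sufficiently high model.
\item[(b)] If $\Delta$ is effective, then $b_P\geq0$ for divisors on
the normalization of $S$.
\item[(c)] If $D$ does not contain $S$, then
$b_P(\Delta+D)=b_P(\Delta)+\ord_PD$.
\item[(d)] Pull back $K+\Delta$ crepantly by a generically finite
map which is \'etale at the generic point of a center $S'$ over $S$.
If $P'$ lies over $P$ with ramification index $e$, then
$1-b_{P'}=e(1-b_P)$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{sub}]
By tie-breaking, an arbitrarily small perturbation of $cM$ has a
unique lc place over the generic point of $S$. The pseudoeffective
cone is closed. So it is enough to treat an effective $\Delta\equiv
cH$ with this property, with $\mu=\mult_{\tau S}\Delta$ in place of
$c\mult_{\tau S}M$.

Let $\kappa_P$ be the order along $P$ of the determinant of
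$T_{\tS}\ra T$. Then $\det N_S=K_{\tS}-K_X-\sum\kappa_PP$. By (a),
the class
$$cH-\det N_S-\sum(b_P+\kappa_P)P$$
is nef. Since $y$ is a section of $H$, it is enough to prove that
$b_P+\kappa_P\geq0$, and in case (2) that
$b_P+\kappa_P\geq(\mu-1)\ord_Py$.

Fix a general point $t_0\in P$, and \'etale coordinates $x$ on $X$
near $f(t_0)$. Let $p:\AA^n\ra\AA^k$ be a general linear map. The
Jacobian of $pxf$ has order $\kappa_P$ along $P$. Near $t_0$, form
$X_1=\tS\times_{\AA^k}X$. It is smooth over $\tS$ and has the
section $(\mathrm{id},f)$. Let $\Delta_1\geq0$ be the ordinary
pull-back of $\Delta$. The crepant pull-back is $\Delta_1$ minus
$\kappa_P$ times the fiber over $P$. By (b), (c) and (d),
$$b_P+\kappa_P=b_P(\Delta_1)\geq0.$$
This proves (1).

For (2), we may assume that $\mu>1$ and $\ord_Py>0$. Trivialize $H$
locally, and write $y(t)$ for $y(f(t))$. Let $\mathcal{Z}$ be the
closure of the set of triples
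$$\Bigl(t,\ z,\ \frac{x(z)-x(f(t))}{y(t)}\Bigr)\in\tS\times\tau
S\times\AA^n,\qquad y(t)\neq0.$$
It is irreducible of dimension $2k$. Since $t_0$ is general in $P$,
its fiber over $t_0$ has pure dimension $k$. The part of this fiber
where $z=f(t_0)$ is open and closed in it, and is an algebraic set
$\mathcal{Z}_0\subset\AA^n$. It is nonempty: take $z=\tau f(t)$, and
note that $x\circ\tau-x$ is divisible by $y$.

The set $\mathcal{Z}_0$ does not depend on $p$. So we may assume
that $p:\mathcal{Z}_0\ra\AA^k$ is finite and surjective. Cut
$\mathcal{Z}$ by the $k$ equations $p=0$ on the last factor. The
result has a component which is quasi-finite and dominant over $\tS$
at a point of $\mathcal{Z}_0$. Its normalization $S'$ has a divisor
$P'$ over $P$. Let $e$ be the ramification index.

Near the generic point of $P'$, the family of surfaces
$X_2=S'\times_{\AA^k}X$ has two distinct sections, given by $f$ and
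by $z$. They meet along $P'$ to order at least $e\ord_Py$. The
pull-back $\Delta_2$ of $\Delta$ has multiplicity at least $\mu$
along the second section. Blow up that section. The crepant
transform of $\Delta_2$ is an effective divisor plus $\mu-1$ times
the exceptional divisor. Properties (b), (c) and (d) now give
$$e\,b_P(\Delta_1)=b_{P'}(\Delta_2)\geq(\mu-1)\,e\ord_Py.\qedhere$$
\end{proof}

\section{Centers of codimension two}\label{two}

\begin{proof}[Proof of Proposition \ref{key}(1)]
Suppose that $\mu=\mult_ZM>1$. Since $M^2\geq\mu^2Z$, the degree of
$Z$ is less than $H^n$. As $\Pic R=\ZZ H$, it follows that
$Z\not\subset R$.

Suppose that $S=\tau Z$ differs from $Z$. Mix $M$ with a small
multiple of a movable boundary through $S$. We may then assume that
$S$ is in the base locus, and still $\mu>1$. Since $c+1-c\mu<1$,
Proposition \ref{sub}(2) shows that $H-\det N_S$ is big. This
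contradicts Proposition \ref{det}(1).

So $\tau Z=Z$. For $D\in\mathcal{M}\subset|dH|$, the divisor
$\pi_*D\in|2dH|$ has multiplicity greater than $2d$ along $\pi(Z)$.
It therefore contains every line of $Y$ meeting $\pi(Z)$. Since $Y$
has Picard number one and is covered by lines, it is connected by
chains of lines \cite[IV.4.14]{K}. So some line meets $\pi(Z)$
without lying in it. The lines with a marked point on $\pi(Z)$ are
cut out by $n$ equations in a $\PP^1\times\PP^{n-1}$-bundle over
$\pi(Z)$. Hence the lines meeting $\pi(Z)$ form a family of
dimension at least $n-2$. By Lemma \ref{general}(1), their union
contains a divisor. This divisor lies in every $\pi_*D$, although
$\mathcal{M}$ has no fixed component.
\end{proof}

\begin{prop}\label{lct}
For every movable boundary $M$, the pair $(X,\frac32M)$ is lc in
codimension $2$.
\end{prop}

\begin{proof}
Suppose that the lc threshold along a subvariety $Z$ of codimension
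$2$ is $c<\frac32$. We know that $\mu_1=\mult_ZM\leq1$. On a general
transversal surface, $c$ is computed by a weighted blow-up
\cite{Kk}. Normalize its weights to $(w,1)$ with $w\geq1$, so that
$M$ has weighted order $(w+1)/c$. Then $(w+1)/(cw)\leq\mu_1\leq1$,
and so $w>2$. Therefore
$$\mult_Z(M^2)\geq\frac{(w+1)^2}{c^2w}>2.$$
By Lemma \ref{classes}(1) below, $Z$ has class $\sigma_{1,1}$.

By Proposition \ref{sub}(1), the class $\frac32H-\det N_Z$ is big.
Let $\Lb$ and $\varphi$ be as in Proposition \ref{det}(2). If
$|\Lb|$ had a moving part, its image would be a nonzero effective
cycle $W$ of codimension $3$ with $\sigma_{2,1}-2W$ effective. Lemma
\ref{classes}(2) excludes this. So $h^0(\Lb)=1$, and $\varphi$ is
proportional to a constant quadratic form. Hence $Z\subset
Z_\lambda$ for some $\lambda\neq0$. By Lemma \ref{general}(3),
$Z_\lambda$ is reduced of pure codimension $2$. Its class is also
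$\sigma_{1,1}$, so $Z=Z_\lambda$.

Thus $Z$ is a local complete intersection which is smooth in
codimension $3$. By Grothendieck's theorem, it is locally factorial.
Its ample divisor $Z\cap R$ is a complete intersection in
$G_\lambda$. The Lefschetz theorem for local complete intersections
gives $\Pic Z=\ZZ H$. By Bott's theorem, $U^*\otimes H^{-j}$ is
acyclic on $G_\lambda$ for $1\leq j\leq n+1$. So the Koszul complex
gives $H^0(Z,U^*)=V^*/\CC\lambda$.

On the blow-up $\tilde X$ of $Z$, the strict transform of $M$ is
$\tilde M\equiv\mu_1h+(1-\mu_1)H$. The pair
$(\tilde X,(\frac32\mu_1-1)E+\frac32\tilde M)$ is not lc along some
prime divisor $\Sigma$ of $E$ which dominates $Z$. Put
$\mu_2=\mult_\Sigma\tilde M$. Then
\begin{equation}\label{fourthirds}
\mu_1+\mu_2>\tfrac43.
\end{equation}
By inversion of adjunction, $\tilde M|_E$ contains $\Sigma$ with a
coefficient $a>\frac23$. The degree of $\tilde M$ on the fibers of
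$E\ra Z$ is $\mu_1\leq1$. So $\mu_1>\frac23$, and $\Sigma\sim h+bH$
for some $b\in\ZZ$.

By (\ref{numbers}), on $E$ we have $h^{n-1}=2(n-1)$ and
$Hh^{n-2}=(n+1)(n-2)$. Intersect $0\leq a\Sigma\leq\tilde M|_E$ with
the nef class $h^{n-2}$. This gives
$$-O(1/n)\leq b\leq\frac{1-\mu_1}{a}+O(1/n)\leq\frac12+O(1/n).$$
Hence $b=0$, and $\Sigma$ is cut out on $E$ by $\lambda'(l)=0$ for
some $\lambda'\in V^*$. The same equation defines a divisor
$D'\sim h$ on $\tilde X$. Since $\tilde M$ is movable, $\tilde
M\cdot D'\geq\mu_2\Sigma$. Intersecting with $h^{n-2}$ gives
$$2\mu_1+2n(1-\mu_1)\geq2(n-1)\mu_2.$$
That is, $\mu_1+\mu_2\leq n/(n-1)$, contrary to (\ref{fourthirds}).
\end{proof}

\begin{lemma}\label{classes}
\begin{enumerate}
\item Let $Z\subset X$ be a subvariety of codimension $2$. If
$H^2-2Z$ is the class of an effective $\QQ$-cycle, then $Z$ has
class $\sigma_{1,1}$.
\item There is no nonzero effective integral cycle $W$ of
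codimension $3$ for which $\sigma_{2,1}-2W$ is the class of an
effective $\QQ$-cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Schubert classes meet effective cycles on $X$ nonnegatively.
Relative to $H^n$, the classes $\sigma_{1,1}$ and $\sigma_{2,1}$
have degree $\rho=\frac{n+1}{4n-2}>\frac14$. The classes $\sigma_2$
and $\sigma_3$ have degrees $1-\rho$ and $1-2\rho$. By Pieri's rule,
$$\sigma_{n-2}\sigma_2=2\tbinom n2,\quad
\sigma_{n-2}\sigma_{1,1}=2(n-1),\quad
\sigma_{n-3}\sigma_3=2\tbinom n3,\quad
\sigma_{n-3}\sigma_{2,1}=(n+1)(n-2).$$

In (1), write $Z=a\sigma_2+b\sigma_{1,1}$ with $a,b\in\ZZ$. Then
$$0<a(1-\rho)+b\rho\leq\tfrac12,\qquad
0\leq a+\tfrac{2b}n\leq\tfrac12+\tfrac1n.$$
So $a$ and $b$ are bounded independently of $n$. The second
inequality gives $a=0$, and then the first gives $b=1$.

In (2), write $W=a\sigma_3+b\sigma_{2,1}$. In the same way,
$$0<a(1-2\rho)+b\rho\leq\rho/2,\qquad 0\leq a+b\cdot O(1/n)\leq O(1/n).$$
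Hence $a=0$ and $0<b\leq\frac12$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(2)]
Let $S$ be a component of the non-lc locus of $(X,\frac32M)$. By
Proposition \ref{lct}, it has codimension at least $3$. Let
$c<\frac32$ be the lc threshold of $M$ at its generic point. Every
lc center of $(X,cM)$ lies in the non-lc locus of $(X,\frac32M)$. So
$S$ is the only such center through that point. By Proposition
\ref{sub}(1), the class $\frac32H-\det N_S$ is big. By Proposition
\ref{det}(2), $\dim S<n/100$.
\end{proof}

\end{document}
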